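\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MSE}{\operatorname{MSE}}
\newcommand{\artanh}{\operatorname{artanh}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Decoding binary node labels on graphs of large girth]{Decoding binary node labels on every graph of large girth: Sharp threshold and optimal partial recovery in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the partial recovery of binary vertex labels from noisy edge parities on a deterministic graph of bounded degree. We show that, on every graph with few short cycles, a polynomial-time algorithm estimates the parities as accurately as an oracle that is told all labels outside a large ball, up to an arbitrarily small change of the noise level. No regularity, expansion or randomness of the graph is assumed. If the spectral gap is bounded below, the same holds for the labels. For expanders of growing girth and flip probability $\eps$, weak recovery therefore has a sharp threshold at $(1-2\eps)^2=p_c$, where $p_c$ is the percolation threshold of the limiting tree, and there is no computational gap. For $d$-regular graphs the threshold is $(d-1)(1-2\eps)^2=1$, however small the gap. The results extend to non-symmetric noise and tolerate the corruption of a small constant fraction of the measurements. The algorithm is a semidefinite program that manufactures the side information needed by belief propagation.
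\end{abstract}

\maketitle

\section{Introduction}

Many inference problems come with a graph that records which pairs of unknowns have been compared. In the simplest one, each vertex of a graph $G$ carries a hidden bit, and each edge reports the XOR of its two bits, flipped with probability $\eps$. Abbe, Bandeira, Bracher and Singer \cite{ABBS} studied exact recovery of the bits, which on random graphs requires logarithmic degree. They left open what happens to partial recovery at constant degree and under non-symmetric noise. They also asked which property of a deterministic graph governs recovery, and whether an efficient algorithm can match the optimal one.

For partial recovery, sharp answers have since been found when $G$ is random. Their proofs average over the graph, so they do not apply to a graph that is handed to the decoder. This paper answers the questions for every bounded-degree graph with few short cycles. The optimal accuracy is determined by the balls of $G$, and it can be reached in polynomial time. The result has several readings.

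\begin{itemize}
\item {\bf Community detection:} In the censored block model of \cite{ABBS}, a pair joined in $G$ is reported as linked with probability $q_1$ within a community and $q_2$ across. We find the threshold and the optimal overlap for all $q_1,q_2$ on expanders of large girth.
\item {\bf Coding:} The parities form a linear code with two message bits per code bit. When the girth is large, optimal bitwise decoding of this code can be approximated efficiently, at every noise level.
\item {\bf Percolation:} Recovery is impossible if $G$ has only small clusters after each edge is kept with probability $(1-2\eps)^2$ \cite{AB1,PW}. We show that this bound is sharp on expanders of large girth.
\item {\bf Spin glasses:} The posterior is the $\pm J$ model on the Nishimori line. We obtain its mutual information on every locally tree-like sequence of bounded-degree graphs.
\end{itemize}

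The proof has two parts. The first is about trees. Suppose that each edge is told one number, a suitably weighted sum of distant labels multiplied by the measurements along the way. Then belief propagation reaches the accuracy of the oracle. The second part computes these numbers although the labels are unknown. Together they form a vector that lies close to a subspace of dimension much smaller than $n$, and the subspace is determined by the measurements. A vector with so few degrees of freedom can be learned from an arbitrarily weak second copy of the measurements, and such a copy can be split off from the first at almost no cost.

\section{Related work}

For exact recovery, the factor of two left open in \cite{ABBS} was removed in \cite{HWX,Ban}, and general graphs were studied in \cite{CSG}.

For partial recovery on Erd\H{o}s-R\'enyi graphs, the threshold is due to \cite{LMX,SKLZ}, following the work on the stochastic block model in \cite{Mas,MNS18,BLM}. Optimal accuracy in the block model follows from \cite{MNS16} and the uniqueness theorem of Yu and Polyanskiy \cite{YP}. Algorithms that tolerate corruptions appear in \cite{DDNS,MRW}, and with optimal accuracy in \cite{HHMRS}. These are the closest earlier results, and all of them concern random graphs.

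On deterministic graphs, \cite{GRSY,AMMSS} give guarantees for small noise, and \cite{BCSH} finds a sharp transition for regular graphs whose degree is at least polylogarithmic. The trace method controls uniformly random signings of regular graphs when the girth is at least of order $(\log\log n)^2$ \cite{MOP}. Our argument uses no trace estimates, and the required girth does not depend on $n$. We know of no earlier result that gives the threshold or the optimal accuracy under our hypotheses.

Several ingredients are borrowed. Lemma~\ref{lem:flow} and inequality \eqref{eq:stringy} are, in substance, due to Lyons \cite{Lyons92} and to Evans, Kenyon, Peres and Schulman \cite{EKPS}; we include their short proofs. Comparing channels one leaf at a time follows \cite{PW,RP}. Running belief propagation from a weak initial signal is the strategy of \cite{MNS16}; see also \cite{JM}. Spending a little fresh randomness on a union bound is the sprinkling method of \cite{AKS}, applied to percolation on expanders in \cite{ABS,BNP}. Uniform noise bounds for semidefinite programs on sparse graphs go back to \cite{GV}. We also use the matching loss of \cite{AHW} and the matrix completion argument of \cite{HSS}. The main new step is Proposition~\ref{prop:sdp}.

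\section{Model and results}

Throughout, $G=(V,E)$ has $n$ vertices and maximum degree at most $\Delta\ge2$. The labels $x_v\in\{\pm1\}$ are independent and uniform, and $x_e=x_ux_v$ for $e=\{u,v\}$. Given $x$, the measurements $Y_e$ are drawn independently from a known kernel $Q(\cdot\,|x_e)$ on a finite alphabet. We write
\[
Q(y|\sigma)=\bar Q(y)\bigl(1+\sigma\tau(y)\bigr),\qquad \theta^2=\sum_y\bar Q(y)\tau(y)^2,
\]
where $\bar Q$ is the average of the two output laws, and we assume $\theta>0$. For additive noise, $\theta=1-2\eps$. For the censored block model,
\[
\theta^2=\frac{(q_1-q_2)^2}{(q_1+q_2)(2-q_1-q_2)}.
\]
For $s\in(0,1]$, let $Q_s$ be the kernel with $s\tau$ in place of $\tau$. It is obtained from $Q$ by replacing the output, with probability $1-s$, by a sample from $\bar Q$.

An estimate $(\hat x_e)$ of the parities, and an estimate $\hat X$ of the labels up to a global flip, have the errors
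\[
\MSE_E=\frac1n\sum_{e\in E}\EE(x_e-\hat x_e)^2,\qquad \MSE_V=\frac1{n^2}\EE\|xx^T-\hat X\|_F^2 .
\]
Along a sequence of graphs, \emph{weak recovery} means $\limsup\MSE_V<1$.

Our benchmark is an oracle. Let $c$ be a vertex or an edge. Let $B_R(c)$ be the subgraph formed by $c$ and the edges that have an endpoint at distance less than $R$ from $c$. Under the kernel $Q_s$, put
\[
m_c(s,R)=\EE\bigl[x_c\bigm|Y\text{ on }B_R(c),\ \text{the labels at distance }R\text{ from }c\bigr],
\]
and
\[
I_V(s,R)=\frac1n\sum_{v\in V}\EE\, m_v(s,R)^2,\qquad I_E(s,R)=\frac1n\sum_{e\in E}\EE\, m_e(s,R)^2 .
\]
By the Markov property, $m_c$ does not change if we also condition on all of $Y$ and on the more distant labels. Hence $I_V$ and $I_E$ are nonincreasing in $R$. They are nondecreasing in $s$.

Call $G$ \emph{$g$-tree-like} if $B_g(v)$ is a tree for all but at most $n/g$ vertices $v$. Every graph of girth larger than $2g$ qualifies. The \emph{spectral gap} of $G$ is the second smallest eigenvalue of its Laplacian $L_G$.

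\begin{theorem}\label{thm:main}
Fix $\Delta$, $Q$, $s\in(0,1)$ and $\eta,\gamma>0$. There are integers $R,g$, a constant $\eta_0>0$ and a randomized polynomial-time algorithm with the following guarantees, for all large $n$ and every $g$-tree-like graph $G$ with measurements drawn from $Q$.
\begin{enumerate}
\item[(a)] The algorithm estimates the parities with
\[
\MSE_E\le |E|/n-I_E(s,R)+\eta .
\]
\item[(b)] If the spectral gap of $G$ is at least $\gamma$, it estimates the labels with
\[
\MSE_V\le 1-I_V(s,R)^2+\eta .
\]
\end{enumerate}
Both bounds remain valid if an adversary who knows $x$ changes $\eta_0n$ of the measurements.
\end{theorem}

Theorem~\ref{thm:converse} shows that no estimator beats these bounds with $s=1$ and $\eta=o(1)$. Since $s$ may be taken arbitrarily close to $1$, the two theorems match. For convergent graph sequences they give a sharp threshold (Corollary~\ref{cor:threshold}), as well as the optimal errors and the mutual information (Corollary~\ref{cor:accuracy}).

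\section{Information Theoretic Bounds}

This section first shows that the oracle cannot be beaten. It then shows that, on a tree, a few linear statistics are as useful as the oracle.

\subsection{A Lower Bound on the Error}

\begin{theorem}\label{thm:converse}
For every graph $G$, every $R$ and all estimators,
\[
\MSE_E\ge |E|/n-I_E(1,R),\qquad \MSE_V\ge1-I_V(1,R)^2-\Delta^{2R+1}/n .
\]
\end{theorem}

\begin{proof}
Write $m_c=m_c(1,R)$. The first bound holds because $m_e$ is the conditional mean of $x_e$ given more than the estimator sees. For the second, let $u,v$ be at distance more than $2R$. Let $\mathcal F_{uv}$ be generated by $Y$, the estimator's own randomness, and the labels at distance at least $R$ from both $u$ and $v$. The posterior factorizes over the two balls, so
\begin{equation}\label{eq:factor}
\EE[x_ux_v\,|\,\mathcal F_{uv}]=m_um_v .
\end{equation}
The variables $m_u$ and $m_v$ depend on disjoint balls and are independent. Thus $\EE(x_ux_v-\hat X_{uv})^2\ge1-\EE m_u^2\,\EE m_v^2$. At most $n\Delta^{2R+1}$ ordered pairs are at distance $2R$ or less.
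\end{proof}

\subsection{Linear Statistics on a Tree}

Call an observation of a uniform sign $z$ \emph{symmetric} if an involution of its output space exchanges the two conditional laws. It is then equivalent to seeing a random \emph{strength} $b\in[0,1]$, independent of $z$, together with a sign of conditional mean $bz$. Its \emph{information}, the second moment of the posterior mean of $z$, is $\EE b^2$.

For a symmetric observation $\nu$ and $\varphi\in[0,1]$, let $\varphi\nu$ be the observation of strength $\varphi b$. This is $\nu$ applied to the product of $z$ and an independent sign of mean $\varphi$. We write $\nu*\nu'$ for two conditionally independent observations, and $\nu\preceq\nu'$ if $\nu$ can be generated from $\nu'$.

On a tree the edge parities are independent and uniform. So an observation $\nu$ of a child, together with the measurement of the connecting edge under $Q_s$, is a symmetric observation $\mathcal E_s\nu$ of the parent. Its strength is $s|\tau(Y)|\,b$, where $Y\sim\bar Q$ is independent of $b$. In particular, $\mathcal E_s$ multiplies information by $s^2\theta^2$, and $\mathcal E_s(\varphi\nu)=\varphi\,\mathcal E_s\nu=\mathcal E_{\varphi s}\nu$.

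Consider a tree with root $u$, cut at depth $r$, and write $|w|$ for the depth of $w$. A \emph{unit flow} is a function $f\ge0$ with $f(u)=1$ whose value at each vertex of depth less than $r$ is the sum of its values at the children. Put $p=s^2\theta^2$. Under $Q_s$, the variables $\xi_e=s\tau(Y_e)x_e/p$ are independent, with mean $1$ and second moment $1/p$. Hence
\begin{equation}\label{eq:martingale}
U_j=\sum_{|w|=j}f(w)\prod_{e\in[u,w]}\xi_e
\quad\text{satisfies}\quad
\EE(U_j-U_{j-1})^2=\frac{1-p}{p^j}\sum_{|w|=j}f(w)^2
\end{equation}
and is a martingale with $U_0=1$. Here $[u,w]$ is the path from $u$ to $w$. The product $x_uU_j$ is a linear function of the labels at depth $j$, with coefficients determined by the measurements. Define $J$ by
\begin{equation}\label{eq:J}
\frac1J=\min_f\Bigl(1+\sum_{j=1}^r\frac{1-p}{p^j}\sum_{|w|=j}f(w)^2\Bigr),
\end{equation}
with $J=0$ if there is no vertex at depth $r$.

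\begin{lemma}\label{lem:flow}
Assume $p<1$. Let $I$ be the information about $x_u$ in the measurements and the labels at depth $r$. Let $\pi$ be the probability that $u$ is connected to depth $r$ when each edge is kept with probability $p$. Then $J\le I\le\pi\le2J$.
\end{lemma}

\begin{proof}
For the minimizing flow, $x_uU_r$ is an estimator of $x_u$ with squared correlation $J$. So $J\le I$.

Let $I_c,\pi_c,J_c$ refer to the subtrees at the children $c$ of $u$. All three equal $1$ at depth $r$. Two observations of strengths $b,b'$ leave the mean square error
\[
\frac{(1-b^2)(1-b'^2)}{1-b^2b'^2}\ge(1-b^2)(1-b'^2),
\]
read as $0$ if $b=b'=1$. Therefore $1-I\ge\prod_c(1-pI_c)$. As $1-\pi=\prod_c(1-p\pi_c)$, induction gives $I\le\pi$.

Splitting the flow optimally among the children in \eqref{eq:J} gives
\[
\frac J{1-J}=\sum_c\frac{pJ_c}{1-pJ_c}.
\]
The function $h(z)=1-\exp(-2z/(1-z))$ is concave on $[0,1]$, with $h(0)=0$, $h'(0)=2$ and $h(1)=1$. If $\pi_c\le h(J_c)$ for all $c$, then $p\pi_c\le h(pJ_c)$, and so $1-\pi\ge\prod_c(1-h(pJ_c))=1-h(J)$. By induction, $\pi\le h(J)\le2J$.
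\end{proof}

We now fix the notation used until the end of the proof of Theorem~\ref{thm:main}:
\[
s_1=\frac{1+s}2,\qquad q=\frac s{s_1}<1,\qquad p_0=s^2\theta^2,\qquad p_1=s_1^2\theta^2 .
\]
The letter $Y'$ denotes measurements drawn from $Q_{s_1}$, and $r$ is a large integer to be chosen.

Let $a=(u,v)$ be a directed edge with tail $u$. Consider the non-backtracking walks of length at most $r$ that start at $u$ and do not begin with the edge $\{u,v\}$. If they end at distinct vertices, they form a tree rooted at $u$. On this tree, let $J_a$ and $f_a$ be the value and the minimizer of \eqref{eq:J} for $p=p_0$. For $j\le r$, define
\[
t_j(a)=\sqrt{J_a}\sum_{|w|=j}f_a(w)\,x_w\prod_{e\in[u,w]}\frac{s_1\tau(Y'_e)}{p_1}.
\]
If the walks do not form a tree, or if none has length $r$, put $J_a=0$ and $t_j(a)=0$. We have $t_r=Ax$, where the matrix $A$ is determined by $G$ and $Y'$ and each of its rows has $\ell^1$ norm at most $p_1^{-r}$.

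The flow is optimal for the noisier parameter $p_0$ but is used at $p_1$. This gives geometric convergence on every tree. Indeed,
\[
(1-p_1)p_1^{-j}\le q^{2j}(1-p_0)p_0^{-j},
\]
so \eqref{eq:martingale} and \eqref{eq:J} yield, for $j\le i\le r$,
\begin{gather}
\EE\,x_ut_j(a)=\sqrt{J_a},\qquad \EE\,t_j(a)^2\le1,\qquad |t_j(a)|\le p_1^{-j},\label{eq:t1}\\
\EE\bigl(t_i(a)-t_j(a)\bigr)^2\le q^{2j},\qquad
\EE\sum_wA_{aw}^2=\frac{J_a}{p_1^{r}}\sum_{|w|=r}f_a(w)^2\le\frac{q^{2r}}{1-p_0}.\label{eq:t2}
\end{gather}

\subsection{The Statistics Are as Good as the Oracle}

Fix $k$ with $q^{2k}\le1/5$, and put $R=k+r$. Let $c$ be a vertex or an edge such that $B_R(c)$ is a tree. Let $D_c$ be the set of directed edges $(u,v)$ where $u$ is at distance $k$ from $c$ and $v$ is its neighbor closer to $c$.

\begin{lemma}\label{lem:compare}
There is a function $F_c(Y',t)\in[-1,1]$ of the measurements on $B_k(c)$ and of a vector $t\in\RR^{D_c}$ with the following properties. It is $1$-Lipschitz in $t$. It is odd in $t$ if $c$ is a vertex, and even if $c$ is an edge. The estimate $\bar m_c=F_c(Y',t_r)$ satisfies
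\[
\EE\,x_c\bar m_c\ge\EE\,\bar m_c^2\qquad\text{and}\qquad\EE\,x_c\bar m_c\ge\EE\,m_c(s,R)^2 .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a standard Gaussian vector in $\RR^{D_c}$. Let $H(Y',t_r+\zeta)$ be the posterior mean of $x_c$ given $Y'$ on $B_k(c)$ and the numbers $t_r(a)+\zeta_a$, $a\in D_c$. Put $F_c(Y',t)=\EE_\zeta H(Y',t+\zeta)$. The Gaussian smoothing of a function bounded by $1$ is $1$-Lipschitz. The parity in $t$ follows from the symmetry $x\to-x$. Also $\EE x_c\bar m_c=\EE H^2\ge\EE\bar m_c^2$ by Jensen's inequality. It remains to show that $\EE H^2\ge\EE m_c(s,R)^2$. We improve the oracle's experiment in two steps.

\emph{Step 1: moving noise from the edges to the leaves.} For symmetric observations,
\begin{equation}\label{eq:stringy}
\varphi(\nu*\nu')\preceq(\varphi\nu)*(\varphi\nu').
\end{equation}
To see this, condition on the strengths $b\ge b'$, where we may assume $b>0$. On both sides, the two output signs have conditional means $\varphi bz$ and $\varphi b'z$. Their product has mean $bb'$ on the left and $\varphi^2bb'$ on the right. On the right, with probability $\alpha$, replace the second sign by the first times an independent sign of mean $b'/b$. The two means do not change, while the mean of the product becomes $(1-\alpha)\varphi^2bb'+\alpha b'/b$. This equals $bb'$ for some $\alpha\in[0,1]$. The three moments determine the law, which proves \eqref{eq:stringy}.

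For $a=(u,v)\in D_c$, let $\nu_a$ be the oracle's observation of $x_u$ through the subtree below $u$. Its information is at most $2J_a$, by Lemma~\ref{lem:flow}. We have $\mathcal E_s\nu=\mathcal E_{s_1}(q\nu)$. Apply \eqref{eq:stringy} one level at a time, moving away from $c$. This shows that the oracle's data can be generated from measurements on $B_k(c)$ drawn from $Q_{s_1}$, together with the observations $q^k\nu_a$, $a\in D_c$. If $c$ is an edge, we also use that $Q_s$ can be generated from $Q_{s_1}$ on $c$ itself.

\emph{Step 2: replacing the leaves.} Let $\mathcal G$ be any data. Add a symmetric observation of $x_u$ of strength $b<1$ that is conditionally independent of everything else given $x_u$. By Bayes' rule, the second moment of the posterior mean of $x_c$ increases by
\[
\EE\Bigl[\operatorname{Cov}(x_c,x_u\,|\,\mathcal G)^2\,\frac{b^2}{1-b^2\mu^2}\Bigr],\qquad\mu=\EE[x_u\,|\,\mathcal G],
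\]
where $b$ is independent of $\mathcal G$. For the observation $q^k\nu_a$ and every $\mu\in[-1,1]$,
\[
\EE\frac{b^2}{1-b^2\mu^2}\le\frac{q^{2k}}{1-q^{2k}}\,2J_a\le\frac{J_a}2 .
\]
The number $t_r(a)+\zeta_a$ is also a symmetric observation of $x_u$, and it depends only on the subtree below $u$ and on $\zeta_a$. By \eqref{eq:t1} its squared correlation with $x_u$ is at least $J_a/2$. So for this observation $\EE[b^2/(1-b^2\mu^2)]\ge\EE b^2\ge J_a/2$. Replacing each $q^k\nu_a$ in turn by $t_r(a)+\zeta_a$ therefore cannot decrease the second moment of the posterior mean of $x_c$.
\end{proof}

\section{Computationally efficient recovery}

The statistics $t_r=Ax$ involve the unknown labels. We now show how to compute them, up to a sign in each neighborhood, from the measurements alone.

\subsection{Splitting the Measurements}

\begin{lemma}\label{lem:split}
Let $\delta=(1-s_1)\theta^2/2$. From each $Y_e$ one can generate a pair $(Y'_e,Y''_e)$ such that, given $x_e$, the two are independent, $Y'_e$ has law $Q_{s_1}(\cdot\,|x_e)$, and $Y''_e$ is a sign of mean $\delta x_e$.
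\end{lemma}

\begin{proof}
Given $Y_e=y$, output $(y',y'')$ with probability
\[
\frac12\Bigl[s_1\mathbf 1_{\{y'=y\}}+(1-s_1)\bar Q(y')+\delta y''\,\bar Q(y')\Bigl(\frac{\tau(y)}{\theta^2}+s_1\tau(y')\Bigr)\Bigr].
\]
These numbers are nonnegative by the choice of $\delta$, and they sum to $1$. Given $x_e=\sigma$, the mean of $\tau(Y_e)$ is $\sigma\theta^2$. Averaging over $y$ thus gives $Q_{s_1}(y'|\sigma)(1+\delta\sigma y'')/2$.
\end{proof}

If $\eta_0n$ of the measurements are corrupted, then $(Y',Y'')$ differs from the uncorrupted pair, generated with the same randomness, on at most $\eta_0n$ edges. Below, $Y'$, $Y''$, $A$ and $t_j$ always denote the uncorrupted objects.

\subsection{The Semidefinite Program}

For a vertex $o$ and an integer $\ell$, let $W_o$ be the set of directed edges whose tail is within distance $\ell$ of $o$. The next result makes no assumption on $G$ beyond the degree bound.

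\begin{proposition}\label{prop:sdp}
For every $\ell$ and $\kappa\in(0,1)$ there are $r$, $\eta_0>0$ and a polynomial-time algorithm with the following property, for all large $n$. Given $(Y',Y'')$, corrupted on at most $\eta_0n$ edges, it outputs vectors $\hat t^{\,o}\in\RR^{W_o}$ such that the expected fraction of vertices $o$ with
\[
\min_\pm\bigl\|\hat t^{\,o}\pm t_r|_{W_o}\bigr\|>\kappa
\]
is at most $\kappa$.
\end{proposition}

\begin{proof}
We use parameters $M\ge2$, $j$, $j'$, $\Lambda$, $r$ and $\eta_0$, chosen in this order. The first five are large, with $j\le j'\le r$, and $\eta_0$ is small. Put
\[
y=t_j,\qquad y'=t_{j'},\qquad K=p_1^{-j'},\qquad\rho=q^{j'/2}.
\]
The letter $C$ denotes constants that depend only on $\Delta$ and $\ell$. Let $\mathcal P$ be the set of ordered pairs of directed edges whose tails are within distance $2\ell$.

\emph{The loss.} Let $\psi(z)=\max(-M,\min(z,M))$ and $\Phi(z)=\int_0^z\psi$. The function $\Phi$ is convex, and $\psi$ is $1$-Lipschitz and bounded by $M$. Hence $\mathcal D(z',z)=\Phi(z')-\Phi(z)-\psi(z)(z'-z)$ satisfies
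\begin{equation}\label{eq:bregman}
\tfrac12\bigl(\psi(z')-\psi(z)\bigr)^2\le\mathcal D(z',z)\le2M|z'-z| .
\end{equation}

Let $(a,b)\in\mathcal P$. Given $Y'$, the number $\psi(y_ay_b)$ is a function of the labels in a ball of radius $2\ell+j$, and it is invariant under a global flip. It is therefore a multilinear polynomial in the parities $x_e$ along a spanning tree of that ball. Substitute $Y''_e/\delta$ for each $x_e$ and call the result $T_{ab}$, making the same choices for $(a,b)$ and $(b,a)$. Then $T_{ab}$ can be computed from the data, and
\[
\EE[T_{ab}\,|\,x,Y']=\psi(y_ay_b).
\]
Let $N$ be the symmetric matrix with entries $T_{ab}-\psi(y_ay_b)$ on $\mathcal P$ and zero elsewhere. There is a constant $L\ge1$ such that $|T_{ab}|\le L$, $\|N\|\le L$, and changing one $Y''_e$ changes the entries of $N$ by at most $L$ in total. By \eqref{eq:t1}, $L$ may be chosen to depend on $M$ and $j$ but \emph{not} on $j'$, $\Lambda$ or $r$.

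\emph{The program.} The variables are vectors $\sigma_a$, one for each directed edge, and $\beta_w$, one for each vertex. With $X_{ab}=\ip{\sigma_a}{\sigma_b}$, solve
\begin{equation}\label{eq:sdp}
\begin{aligned}
\min\quad&\sum_{(a,b)\in\mathcal P}\bigl[\Phi(X_{ab})-T_{ab}X_{ab}\bigr]\\
\text{s.t.}\quad&\|\sigma_a\|\le K,\qquad\sum_a\|\sigma_a\|^2\le Mn,\qquad\|\beta_w\|\le1,\\
&\sum_a\Bigl\|\sigma_a-\sum_wA_{aw}\beta_w\Bigr\|^2\le4\rho^2n .
\end{aligned}
\end{equation}
The constraints are linear in the Gram matrix of the variables, and $\Phi$ is a Huber function. So this is a semidefinite program. Let $\hat X$ come from a solution that is optimal up to $\rho n$. Choose $\hat t^{\,o}$ so that $\hat t^{\,o}(\hat t^{\,o})^T$ is nearest in Frobenius norm to the block of $\hat X$ indexed by $W_o$.

The algorithm builds $A$ and $T$ from the corrupted data. This changes at most $\eta_0n$ times a constant of their entries, each by a bounded amount; the constants depend on $r$ but not on $n$. We take $\eta_0$ so small that, for all $\sigma,\beta$ obeying the norm bounds, the objective changes by at most $\rho n$ and $A\beta$ changes by at most $\rho\sqrt n$ in Frobenius norm.

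\emph{Feasibility.} Let $\Omega$ be the event that
\[
\|y'\|^2\le Mn,\qquad\|y'-Ax\|^2\le\rho^2n,\qquad\|A\|_F^2\le q^rn .
\]
It is determined by $(x,Y')$. By \eqref{eq:t1}, \eqref{eq:t2} and Markov's inequality, it fails with probability at most $\Delta\bigl(1/M+\rho^2+q^r/(1-p_0)\bigr)$. On $\Omega$, the scalars $\sigma=y'$ and $\beta=x$ are feasible.

Let $S$ be the span of the left singular vectors of $A$ with singular value at least $\rho$, and let $\Pi$ be the projection onto $S$. On $\Omega$ we have $\dim S\le q^rn/\rho^2$. Every feasible point has $\|\sigma-A\beta\|_F\le3\rho\sqrt n$ and $\|(I-\Pi)A\beta\|_F\le\rho\sqrt n$. Hence
\begin{equation}\label{eq:nearS}
\|(I-\Pi)\sigma\|_F\le4\rho\sqrt n .
\end{equation}

\emph{The noise is uniformly small.} Condition on $(x,Y')\in\Omega$. We claim that, with probability $1-o(1)$,
\begin{equation}\label{eq:uniform}
|\ip NX|\le CL\sqrt M\,\rho n\qquad\text{for all feasible }X .
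\end{equation}

Take a $\rho\sqrt n$-net, containing $0$, of the ball of radius $\Lambda\sqrt n$ in $S$. Let $\mathcal N$ be its image under the map $z\mapsto[z]$ that truncates each coordinate to $[-\Lambda,\Lambda]$. We may assume $|\mathcal N|\le(1+2\Lambda/\rho)^{\dim S}$. The set $\mathcal N$ does not depend on $Y''$. For $z\in\mathcal N$, the variable $z^TNz$ has mean zero, and it changes by at most $L\Lambda^2$ when one $Y''_e$ changes. McDiarmid's inequality gives
\[
\Pr\bigl(|z^TNz|>\rho n\bigr)\le2\exp\Bigl(-\frac{\rho^2n}{\Delta L^2\Lambda^4}\Bigr).
\]
Choose $r$ so large that $q^r\rho^{-2}\log(1+2\Lambda/\rho)\le\rho^2/(2\Delta L^2\Lambda^4)$. Then with probability $1-o(1)$ we have $|z^TNz|\le\rho n$ for all $z\in\mathcal N$.

Assume this holds. Let $X$ be feasible, and let $z$ be a centered Gaussian vector with covariance $X$. Its distance $d(z)$ from $\mathcal N$ satisfies
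\[
d(z)\le\|z-[z]\|+\|(I-\Pi)z\|+\rho\sqrt n+\|z\|\,\mathbf 1_{\{\|z\|>\Lambda\sqrt n\}} .
\]
The second moment of the first term is at most $3\Delta K^4n/\Lambda^2$, and that of the last is at most $3M^2n/\Lambda^2$. Choose $\Lambda$ so that both are at most $\rho^2n$. With \eqref{eq:nearS} we get $\EE_z\,d(z)^2\le C\rho^2n$. Also $\EE_z\|z\|^2\le Mn$. Therefore
\[
|\ip NX|=|\EE_z\,z^TNz|\le\rho n+L\,\EE_z\bigl[d(z)\bigl(2\|z\|+d(z)\bigr)\bigr]\le CL\sqrt M\,\rho n,
\]
which proves \eqref{eq:uniform}.

\emph{Conclusion.} Up to a term that does not depend on $X$, the uncorrupted objective in \eqref{eq:sdp} equals $\sum_{\mathcal P}\mathcal D(X_{ab},y_ay_b)-\ip NX$. Compare $\hat X$ with the feasible matrix $y'y'^T$ and use \eqref{eq:bregman}. When $\Omega$ and \eqref{eq:uniform} hold, we obtain
\[
\sum_{\mathcal P}\bigl(\psi(\hat X_{ab})-\psi(y_ay_b)\bigr)^2\le4M\sum_{\mathcal P}|y'_ay'_b-y_ay_b|+CL\sqrt M\,\rho n .
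\]
By \eqref{eq:t1} and \eqref{eq:t2}, the sum on the right has expectation at most $Cq^jn$.

Call $o$ \emph{good} if
\[
\max_{a\in W_o}y_a^2\le\frac M2,\qquad\bigl\|(y-t_r)|_{W_o}\bigr\|\le\frac\kappa2,\qquad\sum_{a,b\in W_o}\bigl(\psi(\hat X_{ab})-\psi(y_ay_b)\bigr)^2\le\frac{\kappa^4}{256}.
\]
Each pair in $\mathcal P$ lies in at most $C$ of the sets $W_o\times W_o$. So the expected fraction of vertices that are not good is at most
\[
C\Bigl(\frac1M+\rho^2+\frac{q^r}{1-p_0}+\frac{q^{2j}}{\kappa^2}+\frac{Mq^j+L\sqrt M\rho}{\kappa^4}\Bigr)+o(1).
\]
This is less than $\kappa$ if we choose $M$, then $j$ (which fixes $L$), then $j'$, then $\Lambda$ and $r$ large enough.

At a good vertex no truncation is active, so the block of $\hat X$ is within $\kappa^2/16$ of the block of $yy^T$ in Frobenius norm. Then $\hat t^{\,o}(\hat t^{\,o})^T$ is within $\kappa^2/8$ of it. For any two vectors, $\min_\pm\|z\pm z'\|^4\le2\|zz^T-z'z'^T\|_F^2$. Hence $\hat t^{\,o}$ is within $\kappa/2$ of $\pm y|_{W_o}$, and within $\kappa$ of $\pm t_r|_{W_o}$.
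\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $P=I-L_G/(2\Delta)$, which is symmetric and stochastic. Choose $\ell_0\ge1$ such that $\lambda=(1-\min(1,\gamma/2\Delta))^{\ell_0}$ is at most $\eta/100$. Split the measurements by Lemma~\ref{lem:split}. Apply Proposition~\ref{prop:sdp} with $\ell=\ell_0+k+1$ and $\kappa=\eta/(200\Delta)$, where we may assume $\eta<1$. This fixes $r$ and $R=k+r$. Take $g\ge\max(R+1,1/\kappa)$. Decrease $\eta_0$ so that at most $\kappa n$ vertices are within distance $\ell$ of a corrupted edge.

If $B_R(c)$ is not a tree, put $F_c=0$ and $\bar m_c=0$. Call a vertex $u$ \emph{reliable} if $\hat t^{\,u}$ is within $\kappa$ of $\pm t_r|_{W_u}$ and no corrupted edge is within distance $\ell$ of $u$. The expected fraction of unreliable vertices is at most $2\kappa$.

Each $F_c$ depends on a ball of constant size and is evaluated on a bounded range. It can be tabulated in advance to any constant accuracy, and we ignore this rounding error.

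\emph{Parities.} For each edge $e$, pick an endpoint $u$ and output $\hat x_e=F_e(Y',\hat t^{\,u})$. Since $F_e$ is even and $1$-Lipschitz, $|\hat x_e-\bar m_e|\le\kappa$ when $u$ is reliable. If $B_R(e)$ is a tree, Lemma~\ref{lem:compare} gives
\[
\EE(x_e-\bar m_e)^2\le1-\EE x_e\bar m_e\le1-\EE m_e(s,R)^2 .
\]
This covers all but $\Delta n/g$ edges. So $\MSE_E\le|E|/n-I_E(s,R)+20\Delta\kappa$, which proves (a).

\emph{Labels.} For $u,v$ within distance $\ell_0$, put
\[
Z_{uv}=F_u(Y',\hat t^{\,u})\,F_v(Y',\hat t^{\,u}).
\]
Both factors are odd in $\hat t^{\,u}$, so the unknown sign cancels. For reliable $u$ we get $|Z_{uv}-\bar m_u\bar m_v|\le2\kappa$. Hence
\[
\frac1n\,\EE\sum_{u,v}P^{\ell_0}_{uv}(Z_{uv}-\bar m_u\bar m_v)^2\le12\kappa .
\]
The algorithm outputs a matrix $\hat X$ that minimizes $\sum_{u,v}P^{\ell_0}_{uv}(X_{uv}-Z_{uv})^2$ over $X\succeq0$ with $X_{vv}\le1$. This is a second semidefinite program, and $\bar m\bar m^T$ is feasible for it. By the triangle inequality, the matrix $\Gamma_{uv}=(\hat X_{uv}-\bar m_u\bar m_v)^2$ satisfies $\EE\ip{P^{\ell_0}}\Gamma\le48\kappa n$.

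The entries of $\hat X-\bar m\bar m^T$ are inner products of vectors of norm at most $\sqrt2$. Taking tensor squares, $\Gamma_{uv}=\ip{\alpha_u}{\alpha'_v}$ with $\|\alpha_u\|,\|\alpha'_v\|\le2$. The spectral gap gives $\|P^{\ell_0}-\mathbf 1\mathbf 1^T/n\|\le\lambda$, so $|\ip{P^{\ell_0}-\mathbf 1\mathbf 1^T/n}\Gamma|\le4\lambda n$. It follows that
\begin{equation}\label{eq:completion}
\frac1{n^2}\EE\|\hat X-\bar m\bar m^T\|_F^2\le48\kappa+4\lambda .
\end{equation}

Let $a_1=n^{-1}\sum_v\EE x_v\bar m_v$ and $a_2=n^{-1}\sum_v\EE\bar m_v^2$. Lemma~\ref{lem:compare} gives $a_2\le a_1$ and $a_1\ge I_V(s,R)-1/g$. The pairs $(x_v,\bar m_v)$ at vertices more than $2R$ apart are independent. Therefore
\[
\frac1{n^2}\EE\|xx^T-\bar m\bar m^T\|_F^2=1-2a_1^2+a_2^2+o(1)\le1-I_V(s,R)^2+2\kappa+o(1).
\]
Combining this with \eqref{eq:completion} gives $\MSE_V\le1-I_V(s,R)^2+O(\sqrt\eta)$, with an absolute implied constant. Running the construction with a smaller $\eta$ proves (b). \qed

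\subsection{Graph Sequences}

Let $G_n$ have maximum degree at most $\Delta$ and converge locally to a random rooted tree $(T,o)$. That is, for each $R$, the ball $B_R(v)$ at a uniform vertex converges in law to the ball in $T$. Then $G_n$ is eventually $g$-tree-like for every $g$. Every bounded-degree sequence whose girth tends to infinity has such a subsequence. We call the $G_n$ \emph{expanders} if their spectral gaps are bounded below.

Put $I_V(s)=\lim_R\lim_nI_V(s,R)$, and define $I_E(s)$ in the same way. Let $\pi(p)$ be the probability that the cluster of $o$ in $T$ is infinite when each edge is kept with probability $p$. Let $p_c=\sup\{p\le1:\pi(p)=0\}$.

\begin{corollary}\label{cor:threshold}
If $\theta^2<p_c$, weak recovery is impossible. If $\theta^2>p_c$ and the $G_n$ are expanders, weak recovery is achieved in polynomial time, even when a sufficiently small constant fraction of the measurements is corrupted.
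\end{corollary}

\begin{proof}
Lemma~\ref{lem:flow} gives $\pi(s^2\theta^2)/2\le I_V(s)\le\pi(s^2\theta^2)$. If $\theta^2<p_c$, apply Theorem~\ref{thm:converse}. If $\theta^2>p_c$, apply Theorem~\ref{thm:main} with $s<1$ such that $s^2\theta^2>p_c$, and use $\lim_nI_V(s,R)\ge I_V(s)$.
\end{proof}

The first statement is the known percolation bound \cite{AB1,PW}, and the second shows that it is attained. For $d$-regular expanders of growing girth, $p_c=1/(d-1)$. The threshold for additive noise is thus $(d-1)(1-2\eps)^2=1$, whatever the size of the gap.

For the last result, let $m_o(s)$ be the limit as $R\to\infty$ of the oracle's estimate at the root of $T$. It exists by backward martingale convergence. For an edge $\{o,v\}$ of $T$ and additive noise with $1-2\eps=t$, let $\mu_{ov}(t)$ be the product of the corresponding limits for $x_o$ and $x_v$, computed in the two components left by deleting the edge.

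\begin{corollary}\label{cor:accuracy}
For all but countably many $s\in(0,1]$, statements \textup{(i)} and \textup{(ii)} hold for measurements drawn from $Q_s$. Each of their limits is attained to within any $\eta>0$ in polynomial time.
\begin{enumerate}
\item[(i)] The minimum of $\MSE_E$ tends to $\frac12\EE\deg(o)-I_E(s)$.
\item[(ii)] If the $G_n$ are expanders, the minimum of $\MSE_V$ tends to $1-I_V(s)^2$. The maximum of $n^{-2}\EE\ip{\hat x}x^2$ over estimators $\hat x\in\{\pm1\}^V$ tends to $(\EE|m_o(s)|)^2$.
\end{enumerate}
Moreover, for additive noise with any $\eps\in[0,1/2]$, the mutual information satisfies
\[
\lim_{n\to\infty}\frac{I(x;Y)}n=\frac12\int_0^{1-2\eps}\EE\sum_{v\sim o}\Bigl[\artanh t-\mu_{ov}(t)\artanh\bigl(t\mu_{ov}(t)\bigr)\Bigr]dt .
\]
\end{corollary}

\begin{proof}
The functions $I_V$ and $I_E$ are monotone, so they are continuous at all but countably many $s$. At a point of continuity, apply Theorems~\ref{thm:converse} and~\ref{thm:main} to the kernel $Q_s$, with the slack factor of Theorem~\ref{thm:main} close to $1$. This gives the two mean square errors.

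Let $m=(m_v(s,R))_v$ with $R$ large. By \eqref{eq:factor}, every estimator $\hat x\in\{\pm1\}^V$ satisfies $\EE\ip{\hat x}x^2=\EE\ip{\hat x}m^2+O(n)$. We have $|\ip{\hat x}m|\le\|m\|_1$, and $\|m\|_1/n$ concentrates because the $m_v$ have finite range of dependence. This gives the upper bound on the overlap. For the lower bound, \eqref{eq:factor} also gives
\[
\frac1{n^2}\EE\|\hat X-mm^T\|_F^2=\MSE_V-\bigl(1-I_V(s,R)^2\bigr)+o(1),
\]
which is arbitrarily small for the output of our algorithm. Let $zz^T$ be the nearest matrix of this form to $\hat X$. Then $\min_\pm\|z\pm m\|^2/n$ is small in expectation. The vector $\hat x=\operatorname{sign}(z)$ has $|\ip{\hat x}m|\ge\|m\|_1-2\min_\pm\|z\pm m\|_1$, as required.

Now take additive noise with $1-2\eps=t$. These kernels are the $Q_t$ of the noiseless kernel. Let $\mu_e$ be the posterior mean of $x_e$ given all measurements except $Y_e$. Differentiating $H(Y)-H(Y|x)$ one edge at a time gives
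\[
\frac d{dt}I(x;Y)=\sum_e\EE\bigl[\artanh t-\mu_e\artanh(t\mu_e)\bigr].
\]
By (i) and Pythagoras' theorem, for almost every $t$ the posterior means $\EE[x_e|Y]$ approach the oracle's estimates in averaged mean square, as $n\to\infty$ and then $R\to\infty$. Removing $Y_e$ from either estimate inverts the map $\mu\mapsto(\mu+tY_e)/(1+tY_e\mu)$, and this inverse is Lipschitz for $t<1$. So the empirical law of $\mu_e$ converges to that of $\mu_{ov}(t)$. Each summand lies in $[0,\artanh t]$, and dominated convergence completes the proof.
\end{proof}

\begin{remark}
Some connectivity hypothesis is needed for recovering the labels, since a disjoint union of many graphs can have large girth. None is needed for the parities or for the mutual information.
\end{remark}

\section{Directions and open problems}

We have not settled whether binary labels can show a computational gap on graphs with many short cycles. Proposition~\ref{prop:sdp} does not stand in the way. Its proof applies on any bounded-degree graph to local linear statistics with the moment and decay bounds in \eqref{eq:t1} and \eqref{eq:t2}. What is missing is an analogue of Lemma~\ref{lem:compare}, and in particular of \eqref{eq:stringy}, beyond trees. This appears to be related to the subadditivity question of \cite{AB2}.

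The running time is polynomial, but the constants are far from practical, and so is the girth that the proof requires. It would be useful to have a near-linear-time algorithm, and to allow degrees that grow with $n$. One may also ask whether the exceptional values in Corollary~\ref{cor:accuracy} ever occur. For additive noise on regular trees they do not, by \cite{YP}. Finally, larger alphabets are expected to show a gap already on random graphs. There the natural goal is to match belief propagation with vanishing side information on every graph of large girth.

\end{document}
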